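\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\De}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\hU}{\widehat U}
\newcommand{\oN}{\overline N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title[Singular minimizers in nearly round containers]{Singular volume-constrained energy-minimizing sets in nearly round convex containers}
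\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Volume-constrained minimizers of the capillary free energy in a ball are smooth in every dimension. We prove that this fails in convex containers, from dimension eight on. For every $n\geq8$ and every sufficiently small contact angle $\theta$, we construct a smooth uniformly convex container in $\R^n$, within $O(\theta)$ of the unit ball in each $C^j$ norm, in which the global minimizer of a certain volume is unique and is singular along an $(n-8)$-sphere. The construction also shows that, for $n\geq3$, the interface of a minimizer in such a container can be diffeomorphic to any compact smooth domain of $\R^{n-1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let a liquid fill a set of finite perimeter $E$ in a smooth bounded container $\Om\subset\R^n$. In the absence of gravity, its \textit{free energy} is
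\begin{equation}\label{energy}
\mcF_\beta(E;\Om)=P(E;\Om)-\beta P(E;\p\Om),\qquad \beta=\cos\theta,\quad\theta\in(0,\pi).
\end{equation}
If $E$ minimizes \eqref{energy} at fixed volume, then the regular part of the interface $M=\overline{\p E\cap\Om}$ has constant mean curvature and meets the wall at the angle $\theta$. Here a point is regular if $M$ is near it a $C^2$ hypersurface with boundary in $\p\Om$. The other points form $\sing M$. We are concerned with whether convexity of $\Om$ forces $\sing M$ to be empty.

For $\beta=0$, Sternberg--Zumbrun \cite{SZ98} showed that the interface of a local minimizer in a strictly convex container is connected, and they conjectured that convexity also implies smoothness. They later found a singular local minimizer in a non-convex container \cite{SZ18}. Singular isoperimetric regions in closed Riemannian manifolds were constructed by Niu \cite{Niu24}; see also Marshall-Stevens--Niu \cite{MSN26}. For general $\beta$, Xia--Zhang \cite{XZ21} extended the classification of Wang--Xia \cite{WX19} to sets of finite perimeter. They proved that local minimizers in a ball have flat or spherical interfaces, so that they are smooth for all $n$ and all $\theta$.

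The local theory is as follows. Interior singularities have dimension at most $n-8$. Partial regularity at the wall is due to De Philippis--Maggi \cite{DPM15,DPM17}. It was improved by Chodosh--Edelen--Li \cite{CEL25} and by Wang--Zhang \cite{WZ26}, who obtained the bound $n-6$ for every angle. As $\theta\to0$, minimizing capillary cones converge after rescaling to minimizing cones of the one-phase Bernoulli problem in $\R^{n-1}$ \cite{CEL25}. The latter are flat for $n-1\leq6$ \cite{OAI26}, and need not be flat for $n-1=7$, by De Silva--Jerison \cite{DSJ09}. Firester--Tsiamis--Wang \cite{FTW26a} recently constructed singular minimizing capillary cones in $\R^n_+$ for $n\geq8$ and suitable angles. These cones minimize with their trace held fixed outside a compact set. That is much weaker than minimizing under a volume constraint alone: by \cite{XZ21}, no such cone occurs on a locally minimizing drop in a half-space or a ball.

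Our main result is that singularities do occur in convex containers, even for global minimizers and even when the container is almost a ball.

\begin{theorem}\label{main}
Let $n\geq8$. There are constants $\theta_0>0$ and $C_1,C_2,\ldots$ with the following property. For every $\theta\in(0,\theta_0)$ there exist a smooth uniformly convex container
\[
\Om=\{s\omega:\ \omega\in\Sp^{n-1},\ 0\leq s<\varrho(\omega)\},\qquad \|\varrho-1\|_{C^j(\Sp^{n-1})}\leq C_j\theta\quad\text{for all }j,
\]
and an open set $E\subset\Om$ such that:
\begin{enumerate}
\item up to null sets, $E$ is the only minimizer of $\mcF_{\cos\theta}(\cdot\,;\Om)$ among all sets of finite perimeter in $\Om$ of volume $|E|$;
\item the singular set of $M=\overline{\p E\cap\Om}$ is a round $(n-8)$-sphere contained in $\p\Om$ (two points if $n=8$).
\end{enumerate}
\end{theorem}

Since $\mcF_{-\beta}(\Om\setminus E;\Om)-\mcF_\beta(E;\Om)$ is constant, $\Om\setminus E$ is an example for the angle $\pi-\theta$. In view of \cite{CEL25,OAI26}, eight is the first dimension in which singularities are possible at small angles. We do not use this fact.

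Connectedness is lost in the same regime, in all dimensions.

\begin{theorem}\label{topology}
Let $n\geq3$ and let $D\subset\R^{n-1}$ be a nonempty bounded open set with smooth boundary, not necessarily connected. Then Theorem \ref{main} holds, with constants depending on $D$, when (2) is replaced by: $M$ is smooth and diffeomorphic to $\overline D$.
\end{theorem}

The smallness of $\theta$ is essential to our method. We disprove the capillary counterpart of the Sternberg--Zumbrun conjecture, but obtain nothing for $\beta=0$. We also leave open whether minimizers are smooth at every angle when $n=6,7$.

The idea of the proof is the following. At a small angle, a small amount of liquid forms a film on the wall. After rescaling, its thickness $Y$ solves
\begin{equation}\label{limit}
\De Y+f=0\ \text{ in }\{Y>0\},\qquad |\n Y|=1\ \text{ on }\p\{Y>0\},
\end{equation}
where $f$ records the variations of order $\theta$ in the mean curvature of the wall. Such variations are too small to affect convexity, so $f$ is at our disposal. We first design $f$ and a singular solution $Y$ of \eqref{limit} which is surrounded by barriers. We then perturb $Y$ to an exact constant mean curvature hypersurface and adjust the wall so that Young's law holds. Finally, we trap an arbitrary minimizer between barriers whose distance is halved at each step. No regularity theory for the minimizer is needed.

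Fitting the container to a given surface is an idea used by Concus--Finn \cite{CF91} and in \cite{SZ18}. The perturbation in weighted spaces follows Caffarelli--Hardt--Simon \cite{CHS84}. The use of slowly decaying leaves to preserve minimality near a singular point goes back to Hardt--Simon \cite{HS85}.

Section \ref{Sec2} introduces coordinates and the facts on one-phase cones that we quote. Section \ref{Sec3} contains comparison principles for sets of finite perimeter. The limit configuration is designed in Section \ref{Sec4}, and $\Om$ and $E$ are constructed in Section \ref{Sec5}. Theorems \ref{main} and \ref{topology} are proved in Sections \ref{Sec6} and \ref{Sec7}.

\section{Preliminaries}\label{Sec2}

\subsection{Notation}
We use two small positive parameters $\ep=(\theta,\ell)$, and $o(1)$ refers to $\ep\to0$. For $0\neq X=(X',X'')\in\R^7\times\R^{n-7}$, set
\[
x=\frac{X'}{\ell|X|}\in\R^7,\qquad z=-\frac{\log|X|}{\theta\ell},\qquad r=|x|.
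\]
The symbols $\n$, $\De$ and $B_\rho=\{r<\rho\}$ refer to $\R^7$. The direction of increasing $z$ is called upward.

A function $u(x)$ defines a radial graph $\{z=u(x)\}$. Regard $S=\theta\ell u$ as a function on $\Sp^{n-1}$. Then $|\n_{\Sp}S|^2=\theta^2(|\n u|^2-\ell^2(x\cdot\n u)^2)$, and the mean curvature of the graph is
\[
H[u]=e^{S}\Big(\frac{n-1}{\sqrt{1+|\n_{\Sp}S|^2}}+\dv_{\Sp}\frac{\n_{\Sp}S}{\sqrt{1+|\n_{\Sp}S|^2}}\Big).
\]
Let $\vartheta[u,g]$ be the angle between the upward normals of $\{z=u\}$ and $\{z=g\}$ at a common point. Expanding in $\ep$ gives
\begin{align}
\frac\ell\theta\big(H[u]-(n-1)\big)&=\De u+\mathcal R_\ep(x,u,\n u,\n^2u),\label{Hexp}\\
\frac{1-\cos\vartheta[u,g]}{1-\cos\theta}&=|\n u-\n g|^2+\mathcal R'_\ep(x,\n u,\n g).\label{Aexp}
\end{align}
For $x$ in a fixed ball, the remainders are smooth in all variables up to $\ep=0$ and vanish at $\ep=0$. Moreover $\mathcal R_\ep$ is affine in $\n^2u$. Outside a fixed ball we shall only meet constant $u$, for which $H[u]=(n-1)e^{\theta\ell u}$ and again $\mathcal R_\ep=o(1)$.

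\subsection{A singular one-phase cone}
A \textit{classical solution} is a continuous function $v\geq0$ which has a smooth free boundary $\p\{v>0\}$, is smooth up to it, and solves \eqref{limit} with $f=0$. We write $v_s(x)=sv(x/s)$.

\begin{theorem}[{\cite{FTW26a,FTW26b,DJS22,ESV24}}]\label{cone}
For some $k$ there is a one-homogeneous, $O(7-k)\times O(k)$-invariant function $U\geq0$ on $\R^7=\R^{7-k}\times\R^k$ which is a classical solution away from $0$, whose positivity set has the form $K=\{|x''|<c_0|x'|\}$, and which has the following properties.
\begin{enumerate}
\item There are $\lambda<25/4$ and an invariant $\varphi>0$ on $\overline K\cap\Sp^6$ with $\De_{\Sp^6}\varphi=\lambda\varphi$, and with $\varphi_N=U_{NN}\varphi$ on the boundary, where $N=\n U$.
\item There are classical solutions $v^-\leq U\leq v^+$ on $\R^7$ such that $v^+(0)>0$, $v^-=0$ near $0$, and $\pm(v^\pm-x\cdot\n v^\pm)>0$ on $\overline{\{v^\pm>0\}}$. As $s\to0$, $v_s^\pm\to U$ smoothly up to the free boundaries, locally in $\R^7\setminus\{0\}$.
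\item As $r\to\infty$ in the common positivity set, $v^\pm-U=\pm(c_\pm+o(1))r^{-\gamma_-}\varphi$, where $c_\pm>0$ and $\gamma_\pm=\frac52\pm\sqrt{\frac{25}4-\lambda}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We take for $U$ a seven-dimensional strictly minimizing cone from \cite[Theorem 1.4]{FTW26a}. Property (1) is its strict stability \cite[Theorem 1.1]{FTW26b}. The foliation theorem of \cite{DJS22,ESV24} gives minimizers $v^\pm$ satisfying (2), and (3) with one of the exponents $\gamma_-,\gamma_+$.

As in \cite{HS85}, strict minimality selects $\gamma_-$. Indeed, suppose that a leaf $v$ had the exponent $\gamma_+$. Interpolate between $v_s$ and $U$ on $B_1\setminus B_{1/2}$ in both orders. The sum of the two energies changes by $O(s^{2+2\gamma_+})=o(s^7)$. As $v_s$ minimizes, we get a competitor for $U$ with energy excess $o(s^7)$ whose free boundary misses $B_{cs}$. This is what strict minimality excludes.
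\end{remark}

From now on, \textit{invariant} refers to $O(7-k)\times O(k)$, and all auxiliary sets and functions are chosen invariant. A \textit{signed extension} of $U$ is a one-homogeneous $\hU\in C^\infty(\R^7\setminus\{0\})$ equal to $U$ on $\overline K$ and negative elsewhere. Since $\gamma_-<5/2$, Theorem \ref{cone} gives, for all $a,s>0$,
\begin{equation}\label{slow}
v_s^-\leq(\hU-ar^{-5/2})_+,\qquad(\hU+ar^{-5/2})_+\leq v_s^+\qquad\text{for all large }r.
\end{equation}
By (2), $v_s^+$ increases and $v^-_s$ decreases with $s$. Also $\overline{\{v^->0\}}\subset K$, and $x\cdot\n v^->0$ on the free boundary of $v^-$.

\section{Comparison principles}\label{Sec3}

In this section $g_\ep$ are smooth functions, supported in a fixed ball, with $g_\ep\to g$ in $C^2$. Fix $\Lambda_0>0$ and $T>\max|g|+2$, and put
\[
\Om=\{z>g_\ep(x)\}\cup\{0\},\qquad t=z-g_\ep(x),\qquad f=\De g-\Lambda_0,
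\]
\[
\Lambda=n-1+\Lambda_0\theta/\ell,\qquad\mcE(F)=\mcF_\beta(F;\Om)+\Lambda|F|.
\]
We call $\Om\cap\{z<T\}$ the \textit{collar}. Its volume is at most $C\theta\ell$.

\begin{lemma}\label{collar}
Let $\ep$ be small, and let $F\subset\Om$ be a set of finite perimeter whose volume is at most that of the collar. Then $\mcE(F\cap\{z<T\})\leq\mcE(F)$, with equality only if $F$ lies in the collar up to a null set.
\end{lemma}

\begin{proof}
Let $\mathbf B\subset\Om$ be the closed ball of radius $e^{-\theta\ell T}$ about the origin, and let $m=|F\cap\mathbf B|\leq C\theta\ell$. By submodularity of the perimeter and the isoperimetric inequality,
\[
P(F\setminus\mathbf B;\Om)-P(F;\Om)\leq P(\mathbf B)-P(\mathbf B\setminus F)
\leq(n-1)e^{\theta\ell T}\Big(1-\frac m{|\mathbf B|}\Big)^{-1/n}m.
\]
The coefficient of $m$ is at most $n-1+C\theta\ell$, which is less than $\Lambda$ for small $\ell$.
\end{proof}

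By the direct method \cite[Chapter 19]{Mag12}, $\mcE$ has a minimizer among subsets of the collar, with no volume constraint. Let $F$ be any such minimizer. For a function $w(x)$ and $O\subset\R^7$ we write
\begin{align*}
F\leq w\ \text{ on }O\quad&\text{if}\quad|F\cap\{x\in O,\ t>w(x)\}|=0,\\
F\geq w\ \text{ on }O\quad&\text{if}\quad|\{x\in O,\ 0<t<w(x)\}\setminus F|=0.
\end{align*}
Both relations depend only on $w_+$, and $F\leq2T$ everywhere. We write $F<w$ on $\p O$ if $F\leq w-\delta$ in $O$ near $\p O$ for some $\delta>0$, and similarly for $F>w$. Set
\[
\mcM_\ep[w]=\frac\ell\theta\big(H[g_\ep+w]-\Lambda\big),\qquad
\mcB_\ep[w]=\frac{1-\cos\vartheta[g_\ep+w,g_\ep]}{1-\cos\theta}-1 .
\]

\begin{definition}
Fix an open set $W_0\subset\R^7$. A $C^2$ function $w$ on a closed set, constant for large $r$ if the set is unbounded, is
\begin{itemize}
\item an \textit{upper barrier} if $\mcM_\ep[w]<0$ on $\{w\geq0\}$ and $\mcB_\ep[w]<0$ on $\{w=0\}$;
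\item a \textit{lower barrier} if $\mcM_\ep[w]>0$ on $\{w\geq0\}$ and $\mcB_\ep[w]>0$ on $\{w=0\}\setminus W_0$.
\end{itemize}
\textit{Limit barriers} are defined in the same way, with $\De w+f$ and $|\n w|^2-1$ in place of $\mcM_\ep[w]$ and $\mcB_\ep[w]$.
\end{definition}

By \eqref{Hexp} and \eqref{Aexp}, a $C^2$-compact family of limit barriers, constant outside a common ball, consists of barriers once $\ep$ is small.

\begin{lemma}[Sliding]\label{slide}
Suppose that $F\geq c$ on $W_0$ for some $c>0$. Let $O$ be a ball, the exterior of a ball, or $\R^7$. Let $w_s$, $s\in[0,1]$, be a path of functions on $\overline O$, continuous in the uniform norm.
\begin{enumerate}
\item If each $w_s$ is an upper barrier with $F<w_s$ on $\p O$, and $F\leq w_0$ on $O$, then $F\leq w_1$ on $O$.
\item If each $w_s$ is a lower barrier with $g_\ep+w_s<T$ and $F>w_s$ on $\p O$, and $F\geq w_0$ on $O$, then $F\geq w_1$ on $O$.
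\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set of $s$ with $F\leq w_s$ is closed. To see that it is open, we show that $F\leq w=w_s$ implies $F\leq w-\delta$ for some $\delta>0$. For small $\delta$, the functions $w-\delta'$ with $0\leq\delta'\leq\delta$ are upper barriers. Let $\xi$ be the upward unit normal field of their graphs, and $\oN$ the outer normal of $\Om$. In the layer $\{w-\delta\leq t\leq w\}\cap\overline\Om$ we have $\dv\xi+\Lambda=\Lambda-H>0$. On the part of the wall in this layer we have $\xi\cdot\oN=-\cos\vartheta\leq-\beta$.

The set $Z=F\cap\{x\in O,\ t>w-\delta\}$ lies in the layer and stays away from $\p O$. For almost every $\delta$, its reduced boundary in $\Om$ splits into a part of $\p^*F$ and a part of the graph of $w-\delta$, where its outer normal is $-\xi$. The divergence theorem on $Z$ gives
\[
\mcE(F\setminus Z)\leq\mcE(F)-\int_Z(\dv\xi+\Lambda).
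\]
Hence $|Z|=0$.

(2) Now take $Z=\{x\in O,\ 0<t<w+\delta\}\setminus F$. Let $\xi$ be a field on $\overline Z$ with $|\xi|\leq1$ which is the upward unit normal on the graph of $w+\delta$ and satisfies $\xi\cdot\oN\geq-\beta$ on the trace of $Z$ on the wall. For almost every $\delta$, the same computation gives
\begin{equation}\label{add}
\mcE(F\cup Z)\leq\mcE(F)+\int_Z(\dv\xi+\Lambda).
\end{equation}
The normal field of the graphs of $w+\delta'$ is admissible, because $Z$ has no trace on the wall over $W_0$. It satisfies $\dv\xi+\Lambda<0$, so $|Z|=0$.
\end{proof}

The next lemma provides the set $W_0$.

\begin{lemma}\label{seed}
For every bounded smooth open set $W\subset\R^7$ there is a constant $C_W$, depending only on $W$, with the following property. If $f>C_W$ on $\overline W$ and $\ep$ is small, then on each $W_0\Subset W$ we have $F\geq c$ for some $c>0$.
\end{lemma}

\begin{proof}
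Choose $w\in C^\infty(\overline W)$ with $0<w\leq1$ in $W$, and $w=0$, $|\n w|=2$ on $\p W$. Choose $c_*>0$ with $|\n w|^2+2c_*w>1$ on $\overline W$, and set $C_W=c_*+\max|\De w|$. Let $\nu$ be the upward unit normal field of the level sets of $t-w$. On $\{0\leq t\leq w\}$, let
\[
\xi=\big(1-\theta^2c_*(w-t)\big)\nu .
\]
Then $|\xi|\leq1$, and $\xi=\nu$ on $\{t=w\}$. The Euclidean gradient of $t-w$ has length $(1+o(1))/(\theta\ell)$, so
\[
\frac\ell\theta(\dv\xi+\Lambda)=-(\De w+f)+c_*+o(1)<0.
\]
On the wall,
\[
-\xi\cdot\oN=1-\tfrac12\theta^2\big(|\n w|^2+2c_*w+o(1)\big)<\beta .
\]
These inequalities persist when $w$ is replaced by $w-\delta$ with $\delta>0$ small. As in \eqref{add}, we get $F\geq w-\delta$ on $W$ for almost every such $\delta$. Hence $F\geq w$.
\end{proof}

\section{The limit configuration}\label{Sec4}

\subsection{A bounded profile}
Given a function $\psi>0$, write
\[
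p[Y]=\psi\,\n(Y/\psi)=\n Y-Y\,\n\psi/\psi .
\]
For any constant $\sigma$, the gradient of $Y+\sigma\psi$ at each of its zeros equals $p[Y]$.

\begin{lemma}\label{profile}
There are $\psi>0$ and $Y_1$ in $C^\infty(\R^7\setminus\{0\})$, and $c,\eta>0$, such that:
\begin{enumerate}
\item $\psi$ is homogeneous of degree $-5/2$, and $\De\psi\leq-cr^{-9/2}$.
\item In $B_1$, $Y_1$ equals a signed extension $\hU$. The set $D_1=\{Y_1>0\}$ is bounded and contained in $K$, and $|\n Y_1|=1$ on $\{Y_1=0\}=\p D_1\setminus\{0\}$. For large $r$, $Y_1/\psi$ is a negative multiple of $r^{7/2}$.
\item $|p[Y_1]|<1$ on $\{Y_1<0\}$.
\item The set $\{|Y_1|\leq2\eta r\}$ is bounded, and on it
\[
(|p[Y_1]|^2-1)Y_1\geq cY_1^2/r,\quad p[Y_1]\cdot\n(Y_1/r)>0,\quad|Y_1|\geq c\dist(\cdot,\p D_1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $\overline K\cap\Sp^6$ let $\phi=\varphi-\delta U$. For small $\delta>0$ we have $\phi>0$, $\De_{\Sp^6}\phi<\frac{25}4\phi$, and $\phi_N<U_{NN}\phi$ on the boundary. The maximum principle gives $|\n U|\leq1$, so $U_{NN}\leq0$. Thus $\phi$ is constant on the boundary and increases outwards. Extend $\phi$ slightly. Outside $K$, compose it with a concave nondecreasing function which is the identity up to and near the boundary value and then quickly becomes constant. This gives $\phi>0$ on $\Sp^6$ with $\De_{\Sp^6}\phi<\frac{25}4\phi$. Then $\psi=r^{-5/2}\phi$ satisfies (1).

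Choose a bounded open $D_1\subset K$ which equals $K$ in $B_3$ and has smooth boundary away from $0$. Let $Y_0$ be a defining function, positive in $D_1$, with unit gradient on $\p D_1\setminus\{0\}$, equal to a signed extension of $U$ in $B_2$ and to $-r$ for large $r$. On $\p D_1\setminus\{0\}$, with $N=\n Y_0$,
\begin{equation}\label{robin}
\p_N|p[Y_0]|^2=2\big((Y_0)_{NN}-\psi_N/\psi\big).
\end{equation}
This is positive in $B_2$. Replace $Y_0$ by $Y_0e^{C\chi Y_0}$, where $\chi\geq0$ has compact support, vanishes in $B_1$, and equals $1$ on $\overline D_1\setminus B_2$. This adds $2C\chi$ to $(Y_0)_{NN}$, so \eqref{robin} is positive everywhere for large $C$. By compactness, and homogeneity near $0$, (4) holds for $Y_0$ with some $\eta_0$.

It remains to arrange (3). Choose $\zeta_0>0$ with $\zeta_0\max\phi\leq\min\{\eta_0,1/4\}$. Let $m$ be smooth, concave and nondecreasing, with $m(\zeta)=\zeta$ near $0$ and $m$ constant on $[\zeta_0,\infty)$. Set $Y_1=Y_0$ on $D_1$. Elsewhere set $Y_1=-r\phi\,m(\zeta)$, where $\zeta=-Y_0/(r\phi)$. There
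\[
p[Y_1]=m'\,p[Y_0]-\tfrac72\phi\,(m-\zeta m')\,x/r,\qquad0\leq m-\zeta m'\leq\zeta_0(1-m').
\]
So $|p[Y_1]|\leq m'|p[Y_0]|+\frac78(1-m')<1$ on $\{Y_1<0\}$. Finally (4) holds for small $\eta$, since then $Y_1=Y_0$ on $\{|Y_1|\leq2\eta r\}$.
\end{proof}

Points of $\p\{v^->0\}$ at which $U/r$ is small are far from the origin, so $\n v^-$ is close to $\n U$ there. After decreasing $\eta$, we may thus assume that $\n v^-\cdot\n(U/r)>0$ on $\p\{v^->0\}\cap\{U\leq2\eta r\}$.

Let $K'\subset\{U>\eta r,\ r>3/2\}$ be obtained by rounding the edge of this set inside $\{U<2\eta r,\ r<7/4\}$. We do this so that, on the rounded part, the inner normal $n'$ is a nonnegative combination of $x$ and $\n(U/r)$. Then
\begin{equation}\label{align}
\n v_s^-\cdot n'>0\quad\text{on }\p K'\cap\p\{v^-_s>0\},\quad\text{for every }s>0.
\end{equation}

\subsection{Barriers near the vertex}

\begin{lemma}\label{core}
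Let $a,\delta>0$ and let $Q\subset\R^7\setminus\{0\}$ be compact. There are $R>3$, with $Q\subset B_R$ and $a\psi<\eta R$ on $\p B_R$, and continuous paths $w^\pm_s\in C^2(\overline B_R)$, $s\geq0$, such that:
\begin{enumerate}
\item $\De w_s^+<0$ on $\{w_s^+\geq0\}$, $|\n w^+_s|<1$ on $\{w_s^+=0\}$, and $w_s^+>0$ on $\overline K$.
\item $\De w_s^->0$ and $\{w_s^-\geq0\}\subset K$. At zeros of $w_s^-$ we have $|\n w_s^-|>1$, and at zeros on $\p K'$ also $\n w_s^-\cdot n'>0$.
\item $w_1^-<0<w_1^+$, and $w_s^\pm=w_1^\pm\pm(s-1)$ for $s\geq1$.
\item On $\p B_R$, $w_s^+>\hU+a\psi$ wherever $\hU+a\psi\geq0$, and $w_s^-<(\hU-a\psi)_+$.
\item On $Q$, $w_0^+\leq(\hU+\delta)_+$ and $w_0^-\geq U-\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $v^+$ smoothly across its free boundary to a function $\hat v^+$ that is negative outside $\overline{\{v^+>0\}}$. Choose $\sigma_0$ so small that, near $Q$, we have $v^-_{\sigma_0}\geq U-\delta/2$, and $v^+_{\sigma_0}\leq\hU+\delta/2$ on $\overline{\{v^+_{\sigma_0}>0\}}$. By \eqref{slow} and monotonicity in $\sigma$, we can choose $R$ so large that
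\begin{equation}\label{gap}
v^-_\sigma\leq(\hU-2a\psi)_+,\qquad(\hU+2a\psi)_+\leq v^+_\sigma\qquad\text{on }\p B_R\text{ for all }\sigma\geq\sigma_0.
\end{equation}
Choose $\sigma_1$ with $v^-_{\sigma_1}=0<v^+_{\sigma_1}$ on $\overline B_R$. For small $\iota>0$, let $m$ be smooth and convex, with $m=0$ on $[0,\iota^2/4]$ and $m'=1+\iota$ on $[\iota^2/2,\infty)$. For $s\in[0,1]$ and $\sigma=(1-s)\sigma_0+s\sigma_1$, set
\[
w^+_s=(1-\iota)\hat v^+_\sigma+\iota^2(2-r^2/R^2),\qquad w^-_s=m(v_\sigma^-)-\iota^2(2-r^2/R^2).
\]
Define $w^\pm_s$ for $s>1$ by (3).

The zeros of $w_s^\pm$ lie within $O(\iota^2)$ of the free boundary of $v^\pm_\sigma$. There $|\n w^\pm_s|=1\mp\iota+O(\iota^2)$, and \eqref{align} gives the last claim in (2). The function $\De\hat v^+_\sigma$ vanishes to infinite order at the free boundary, so $\De w_s^+\leq-14\iota^2/R^2+O(\iota^4)$ on $\{w^+_s\geq0\}$. The function $m(v_\sigma^-)$ is smooth and subharmonic. For small $\iota$, this proves (1) and (2), while (4) and (5) follow from \eqref{gap} and the choice of $\sigma_0$.
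\end{proof}

\subsection{Choice of the forcing term}
We fix constants in the following order.

Let $A$ be a large number, depending only on the data of Lemma \ref{profile}. It is specified in the proof of Lemma \ref{fine}. Choose $\tau_1\geq1$ with
\begin{equation}\label{tau1}
\tau_1\psi\geq U+1\quad\text{and}\quad\De\hU+\tau_1\De\psi<0\qquad\text{on }\overline B_2\setminus\{0\}.
\end{equation}
Apply Lemma \ref{core} with
\begin{equation}\label{first}
a=2,\qquad Q=\{A/4\leq r\leq2A\},\qquad\delta=\tfrac14\min_Q\psi,
\end{equation}
to get $R$ and $w_s^\pm$. Put $\tau_0=(2R)^{-7/2}$. Apply the lemma again with
\begin{equation}\label{second}
a=\tau_1,\qquad\widetilde Q=\{A\tau_0^{2/7}/2\leq r\leq3\},\qquad\delta=\tfrac14\tau_0\min_{\widetilde Q}\psi,
\end{equation}
to get $\widetilde R$ and $\widetilde w_s^\pm$.

Fix $L>\widetilde R$, and let $Y_L(x)=LY_1(x/L)$ and $D=LD_1$. Then $Y_L=\hU$ in $B_L$. Parts (3) and (4) of Lemma \ref{profile} are scale invariant, so they hold for $Y_L$ with the same constants. Choose $L_1>L$ such that $\{Y_L\geq-2\eta r\}\Subset B_{L_1}$ and $Y_L/\psi=-c_1r^{7/2}\leq-2$ outside $B_{L_1}$.

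We alter $Y_L$ and $\psi$ far out, keeping their names. For $r>2L_1$, replace $r^{7/2}$ by a nondecreasing function of no greater slope which is constant for $r\geq3L_1$. Then, keeping $Y_L/\psi$ fixed, change $\psi$ on $\{r>3L_1\}$ to a positive function that is constant for $r\geq4L_1$. We still have $|p[Y_L]|<1$ on $\{Y_L<0\}$.

Finally, let $D'\Subset D\setminus\overline B_1$ be the smooth open set equal to $K'$ in $B_L$ and to $\{Y_L>\eta r\}$ outside $B_2$.

\begin{proposition}\label{design}
There are $g,b\in C_c^\infty(\R^7)$ with $b\geq0$ and $\{b>0\}=D'$, constants $\Lambda_0>0$ and $\tau_2>\tau_1$, and smooth open sets $W_0\Subset W\Subset D'$, such that $Y=Y_L+b$ and $f=\De g-\Lambda_0$ satisfy:
\begin{enumerate}
\item $f>C_W$ on $\overline W$, and $|Y|<\tau_2\psi$ everywhere.
\item $\De Y+f\leq\De\hU$ in $B_{L_1}\setminus\{0\}$, with equality in $B_1$ and near $\overline D$.
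\item For $0<\tau\leq\tau_2$, the functions $Y+\tau\psi$ and $Y-\tau\psi$ are limit upper and lower barriers on $\{r\geq2\}$. If moreover $\tau\geq\tau_1$, this holds on $\{r\geq r_0\}$ for every $r_0>0$.
\item On $\overline B_{\widetilde R}$, $\widetilde w_s^++b$ is a limit upper barrier for $s\geq0$, and $\widetilde w^-_s+b$ is a limit lower barrier for $0\leq s\leq s_*:=1+\tau_1\max_{\p B_1}\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\De h=-1$ in $D'$ and $h=0$ on $\p D'$. By the Hopf lemma, $\n h$ is a positive multiple of the inner normal on $\p D'$. Set $b=\kappa\psi e^{-1/h}$ in $D'$ and $b=0$ elsewhere, with $\kappa$ large.

At critical points of $h$ we have $\De(\psi e^{-1/h})=e^{-1/h}(\De\psi-\psi h^{-2})<0$. Choose neighborhoods $W_0\Subset W\Subset D'$ of the critical set with $\De(\psi e^{-1/h})<0$ on $\overline W$. For large $\kappa$,
\begin{equation}\label{bigf}
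-\De Y>C_W\quad\text{on }\overline W.
\end{equation}

\textbf{Step 1. The gradient conditions.}
The zeros of $Y+\tau\psi$ and of $\widetilde w^+_s+b$ lie outside $\overline{D'}$. The gradient there has norm less than $1$, by Lemmas \ref{profile}(3) and \ref{core}(1).

Let $x\notin W_0$ be a zero of $Y-\tau\psi$, with $r\geq2$ or $\tau\geq\tau_1$. If $x\notin D'$, then $r\geq2$ by \eqref{tau1}. So $0<Y_L\leq\eta r$ at $x$, and $|p[Y]|>1$. In $D'$ we have
\[
p[Y]=p[Y_L]+bh^{-2}\n h,
\]
and $p[Y_L]$ is bounded. Consider a thin neighborhood of $\p D'$, chosen independently of $\kappa$.
\begin{itemize}
\item Where $r\geq2$ in this neighborhood, $|p[Y_L]|>1$ and $p[Y_L]\cdot\n h>0$ by Lemma \ref{profile}(4). Hence $|p[Y]|>1$.
\item At zeros with $r<2$ in this neighborhood, $b=\tau\psi-U\geq1$. Hence $bh^{-2}|\n h|$ is large, and $|p[Y]|>1$.
\item On the rest of $D'\setminus W_0$, $bh^{-2}|\n h|\to\infty$ uniformly as $\kappa\to\infty$.
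\end{itemize}

For $\widetilde w_s^-+b$, zeros outside $D'$ are covered by Lemma \ref{core}(2). Suppose that, along a sequence $\kappa\to\infty$, there are zeros in $D'$ with $s\leq s_*$ and $|\n(\widetilde w_s^-+b)|\leq1$. Then $b$ and $\n b$ are bounded at these points. So a subsequence converges to some $x\in\p K'$. Since $|\n b|/b\to\infty$ along it, we have $b\to0$ and $\n b\to\mu n'(x)$ with $\mu\geq0$. In the limit, $\widetilde w_s^-(x)=0$ and $|\n\widetilde w^-_s+\mu n'|\leq1$ for some $s$. This contradicts Lemma \ref{core}(2).

We now fix $\kappa$ large, and then $\tau_2>\tau_1$ with $|Y|<\tau_2\psi$.

\textbf{Step 2. The interior conditions.}
Define, provisionally,
\[
f=-\chi_1\De(Y-\hU)-\Lambda_0\chi_2 .
\]
Here $\chi_1\in C_c^\infty(B_{2L_1})$ equals $1$ on $B_{L_1}$. The smooth function $0\leq\chi_2\leq1$ vanishes in $B_1$ and near $\overline D$, and equals $1$ on $\{r\geq2,\ d\geq d_0\}$, where $d=\dist(\cdot,D)$ and $d_0$ is small. Since $Y=\hU$ in $B_1$, $f$ is smooth, and (2) holds. On $D$ we have $f=-\De Y$, so (1) follows from \eqref{bigf}. In $B_L$ we have $f+\De b\leq0$, with equality on $K$. With Lemma \ref{core} and Step 1, this proves (4).

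On $\overline D\setminus\{0\}$ we have $\De(Y\pm\tau\psi)+f=\pm\tau\De\psi$, which has the required sign. This settles the lower barriers in (3). For the upper ones, note that $\De\hU$ is smooth, homogeneous of degree $-1$, and zero on $K\supset D$. Therefore
\begin{equation}\label{flat}
|\De\hU|\leq Cd^2/r^3,
\end{equation}
with $C$ depending only on $\hU$. Consider a point outside $\overline D$ at which $Y+\tau\psi\geq0$.
\begin{itemize}
\item If $r\geq2$ and $d\leq d_0$, then $d\leq C\tau$. So $\De(Y+\tau\psi)+f\leq Cd_0\tau-c\tau<0$ when $d_0$ is small.
\item If $r\geq2$ and $d\geq d_0$, then $\De(Y+\tau\psi)+f<0$ for all $\tau\leq\tau_2$ when $\Lambda_0$ is large.
\item If $r\leq2$ and $\tau\geq\tau_1$, the same follows from (2) and \eqref{tau1}.
\end{itemize}

\textbf{Step 3. The wall.}
The function $f+\Lambda_0$ has compact support. Let $g$ be its Newtonian potential, cut off between the radii $L_2$ and $2L_2$. For large $L_2$, the function $\De g-\Lambda_0$ equals $f$ in $B_{L_2}$ and is negative outside. There $Y$ and $\psi$ are constant, so we may replace $f$ by $\De g-\Lambda_0$.
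\end{proof}

\section{The container and the critical set}\label{Sec5}

For a function on a cone, let $\|w\|_{C^{j,\alpha}_a}$ be the supremum over $\rho>0$ of the $C^{j,\alpha}$ norm of $\rho^{-a}w(\rho\,\cdot)$ on $\{1\leq r\leq2\}$. We fix $\alpha\in(0,1)$.

\begin{proposition}\label{exact}
For small $\ep$ there are an equivariant diffeomorphism $\Phi_\ep$ of $\R^7\setminus\{0\}$ and smooth invariant functions $a_\ep,g_\ep$ on $\R^7$ such that:
\begin{enumerate}
\item $\Phi_\ep-\mathrm{id}\to0$ in $C^{4,\alpha}_1$, and $a_\ep\to1$, $g_\ep\to g$ in $C^3$. The $g_\ep$ are bounded in every $C^j$.
\item $a_\ep=1$ and $g_\ep=g$ in $B_{3/4}$. Outside a fixed ball the same holds, and $\Phi_\ep=\mathrm{id}$.
\item The function $Y_\ep=(a_\ep Y)\circ\Phi_\ep^{-1}$ satisfies $\mcM_\ep[Y_\ep]=0$ in $D_\ep=\Phi_\ep(D)$, and $\mcB_\ep[Y_\ep]=0$ on $\p D_\ep\setminus\{0\}$.
\end{enumerate}
\end{proposition}

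\begin{proof}
\textbf{Step 1. The hypersurface.}
The function $g^*=g+Y-\hU$ is smooth on $\R^7$. By Proposition \ref{design}(2), $\De g^*=\Lambda_0$ near $\overline D$.

We have $\n U\neq0$ on $\overline K\setminus\{0\}$, because $x\cdot\n U=U$ in $K$ and $|\n U|=1$ on $\p K$. For a small invariant $w\in C^{4,\alpha}_1(\overline K)$, put
\[
\Phi=\mathrm{id}-w\,\n U/|\n U|^2,\qquad y=U\circ\Phi^{-1}.
\]
Let $\chi$ be a radial cut-off function equal to $1$ on $B_{L_1}$. We solve
\begin{equation}\label{system}
\begin{cases}
\De y+\chi\,\mathcal R_\ep\big(x,g^*+y,\n(g^*+y),\n^2(g^*+y)\big)=0&\text{in }\Phi(K),\\
|\n y|^2-1+\chi\,\mathcal R'_\ep\big(x,\n(g^*+y),\n g^*\big)=0&\text{on }\Phi(\p K\setminus\{0\}).
\end{cases}
\end{equation}
After composition with $\Phi$, the left sides define a $C^1$ map of $(\ep,w)$ into the invariant part of $C^{2,\alpha}_{-1}(\overline K)\times C^{3,\alpha}_0(\p K)$. Here we use that $\mathcal R_\ep$ is affine in the Hessian. The map vanishes at $(0,0)$, and its derivative in $w$ there is
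\[
w\longmapsto\big(\De w,\ 2(w_N-U_{NN}w)\big).
\]
This dilation-invariant elliptic boundary problem is an isomorphism on invariant functions, unless it has a nonzero invariant solution homogeneous of a degree $\mu$ with $\operatorname{Re}\mu=1$; see \cite{MP78}. The problem on the link is self-adjoint, so $\mu(\mu+5)$ would be real, and $\mu=1$. An invariant harmonic function of degree one in $K$ solves a second order ODE and is regular at $x''=0$ (even, if $k=1$). It is therefore a multiple of $U$. But $U_N-U_{NN}U=1$ on $\p K$. So there is no such solution.

The implicit function theorem gives solutions $w_\ep\to0$ of \eqref{system}. By Schauder estimates they are smooth, and bounded in every $C^j$ on compact subsets of $\overline K\setminus\{0\}$. Extend $\Phi-\mathrm{id}$ across $\p K$, equivariantly and with the same bounds, and cut it off outside $B_{2L_1}$. This defines $\Phi_\ep$. Put $u_\ep=g^*+\hU\circ\Phi_\ep^{-1}$. For small $\ep$, $D_\ep$ lies in the set where $\De g^*=\Lambda_0$. By \eqref{Hexp} and \eqref{system}, $H[u_\ep]=\Lambda$ in $D_\ep$.

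\textbf{Step 2. The wall.}
We set $g_\ep=u_\ep-(a_\ep Y)\circ\Phi_\ep^{-1}$. Then $g_\ep+Y_\ep=u_\ep$ for any choice of $a_\ep$, so $\mcM_\ep[Y_\ep]=0$ in $D_\ep$.

Since $Y=0$ on $\p D$, the condition $\mcB_\ep[Y_\ep]=0$ at $\Phi_\ep(x)$, for $x\in\p D\setminus\{0\}$, is a scalar equation for the value $a_\ep(x)$. As $\ep\to0$ it tends to $a^2=1$. It thus has a unique solution near $1$, which is smooth in $x$. On $\p D\cap B_L$ this solution is $1$, because $Y=\hU$ nearby and \eqref{system} holds. Extend $a_\ep-1$ from $\p D$ to a function supported in a fixed compact set outside $B_2$. Then (1) and (2) follow from the formula
\[
g_\ep=g^*+(\hU-a_\ep Y)\circ\Phi_\ep^{-1}.\qedhere
\]
\end{proof}

The container $\Om$ is the one defined by $g_\ep$, and
\begin{equation}\label{E}
E=\{0<t<Y_\ep(x)\}.
\end{equation}
Since $Y_\ep$ is an exact solution, there are barriers arbitrarily close to it.

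\begin{lemma}\label{fine}
For small $\ep$ and all $\tau\in(0,\tau_0]$, the functions $Y_\ep+\tau\psi$ and $Y_\ep-\tau\psi$ are upper and lower barriers on $\{r\geq A\tau^{2/7}/2\}$.
\end{lemma}

\begin{proof}
In this proof, $C$ and $c$ depend only on the data of Lemma \ref{profile}, and $o(1)$ is uniform in $\tau$ and $x$. Both functions are negative outside $B_{L_1}$. In the rest of the region,
\begin{equation}\label{small}
\tau\psi\leq CA^{-7/2}r\leq\eta r/2
\end{equation}
if $A$ is large. By \eqref{Hexp} and the bounds $|\n^jY_\ep|=O(r^{1-j})$ for $j\leq2$,
\begin{equation}\label{lin}
\mcM_\ep[Y_\ep\pm\tau\psi]=\mcM_\ep[Y_\ep]\pm\tau\big(\De\psi+o(1)r^{-9/2}\big).
\end{equation}
This has the required sign on $\overline{D_\ep}$, which contains $\{Y_\ep-\tau\psi\geq0\}$.

Suppose that $Y_\ep+\tau\psi\geq0$ at $\Phi_\ep(x)$, where $x\notin\overline D$. Then $d=\dist(x,D)\leq C\tau\psi$ by Lemma \ref{profile}(4). The function $\mcM_\ep[Y_\ep]\circ\Phi_\ep-(\De Y+f)$ vanishes on $D$, and its gradient is $o(1)r^{-2}$. By Proposition \ref{design}(2), \eqref{flat} and \eqref{small},
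\[
\mcM_\ep[Y_\ep](\Phi_\ep(x))\leq C\frac{d^2}{r^3}+o(1)\frac d{r^2}\leq\big(CA^{-7/2}+o(1)\big)\tau r^{-9/2}.
\]
Since $\De\psi\leq-cr^{-9/2}$, \eqref{lin} shows that $\mcM_\ep[Y_\ep+\tau\psi]<0$ at this point if $A$ is large. This and \eqref{small} are the only conditions on $A$.

At a zero of $Y_\ep\pm\tau\psi$, the gradient is $p[Y_\ep]$. So the value of $\mcB_\ep$ there is
\[
q_\ep=|p[Y_\ep]|^2-1+\mathcal R'_\ep\big(x,\n g_\ep+p[Y_\ep],\n g_\ep\big),
\]
a function of position that does not involve $\tau$. The difference $q_\ep\circ\Phi_\ep-(|p[Y]|^2-1)$ vanishes on $\p D\setminus\{0\}$ and has gradient $o(1)r^{-1}$. By Lemma \ref{profile}(4), $q_\ep\circ\Phi_\ep$ has the sign of $Y$ on $\{0<|Y|\leq\eta r\}\cap B_{L_1}$. By \eqref{small}, the image of this set under $\Phi_\ep$ contains all the zeros in question.
\end{proof}

\section{Singular minimizers in nearly round containers}\label{Sec6}

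\begin{proof}[Proof of Theorem \ref{main}]
Choose $T$ larger than $2+\max|g|+\max w_+$ for $w=Y$, $w=w^-_s$ and $w=\widetilde w^-_s+b$, for all $s\geq0$. Let $\ep$ be small, and let $F$ minimize $\mcE$ among subsets of the collar. We shall prove that $F=E$.

By Proposition \ref{design}(1) and Lemma \ref{seed}, $F\geq c>0$ on $W_0$. So Lemma \ref{slide} applies. Steps 1 and 2 use finitely many compact families of limit barriers, all independent of $\ep$. These are barriers for small $\ep$.

\textbf{Step 1. A rough bound.}
Choose $r_0$ with $Y+\tau_1\psi>2T$ on $\overline B_{r_0}\setminus\{0\}$. On $\{r>r_0\}$, slide $Y+\tau_2\psi+s$ from $s=2T$ to $s=0$, and then $Y+\tau\psi$ from $\tau_2$ to $\tau_1$. On $\{r>1\}$, slide $Y-\tau\psi$ from $\tau_2$ to $\tau_1$. This function is negative everywhere at the start, and it is always negative on $\overline B_1$ by \eqref{tau1}. We obtain
\begin{equation}\label{rough}
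Y-\tau_1\psi\leq F\leq Y+\tau_1\psi\qquad\text{on }\{r>0\}.
\end{equation}

\textbf{Step 2. Starting the iteration.}
For $\tau>0$ consider the statement
\begin{equation}\tag{$\mathrm P_\tau$}
Y_\ep-\tau\psi\leq F\leq Y_\ep+\tau\psi\qquad\text{on }\{r>A\tau^{2/7}\}.
\end{equation}
We prove it for $\tau=\tau_0$. In $B_L$ we have $Y=\hU+b$. At points of $\p B_{\widetilde R}$ where $b>0$, we have $\hU>\eta\widetilde R>\tau_1\psi$. So \eqref{rough} and Lemma \ref{core}(4) give
\[
\widetilde w^-_s+b<F<\widetilde w^+_s+b\qquad\text{on }\p B_{\widetilde R},\text{ for all }s\geq0.
\]
On $B_{\widetilde R}$ we have $F\leq\widetilde w^+_s+b$ for $s=1+2T$. We also have $F\geq\widetilde w^-_{s_*}+b$, because this function is negative off $D'$ and is less than $Y-\tau_1\psi$ on $D'$. Slide both families to $s=0$. By Lemma \ref{core}(5) and \eqref{second},
\[
Y-\tfrac14\tau_0\psi\leq F\leq Y+\tfrac14\tau_0\psi\qquad\text{on }\widetilde Q.
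\]
This supplies the condition on $\p B_2$ for sliding $Y\pm\tau\psi$ on $\{r>2\}$ from $\tau_1$ to $\tau_0/2$. Hence $F$ lies between $Y\pm\frac12\tau_0\psi$ on $\{r>A\tau_0^{2/7}\}$. Since $Y_\ep\to Y$ uniformly and $\inf\psi>0$, $(\mathrm P_{\tau_0})$ follows.

\textbf{Step 3. $(\mathrm P_\tau)$ implies $(\mathrm P_{\tau/2})$ for $0<\tau\leq\tau_0$.}
Let $\rho=\tau^{2/7}$, so that $R\rho\leq1/2$. In $B_{3/4}$ we have $g_\ep=g$ and $f=0$. Consider $w(x)=\rho\,w_s^\pm(x/\rho)$ on $\overline B_{R\rho}$, for $0\leq s\leq1+2T/\rho$. The quantities $w$, $\n w$ and $\rho\n^2w$ are bounded independently of $\rho$ and $s$. By \eqref{Hexp} and \eqref{Aexp},
\[
\rho\,\mcM_\ep[w](\rho x)=\De w^\pm_s(x)+o(1),\qquad\mcB_\ep[w](\rho x)=|\n w_s^\pm(x)|^2-1+o(1),
\]
uniformly in $\rho$ and $s$. By Lemma \ref{core}(1)--(3), these functions are barriers as soon as $\ep$ is below a threshold independent of $\tau$.

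Under this rescaling, $\tau\psi$ becomes $\psi$, and $Y_\ep$ becomes $\hU+o(1)$, uniformly in $\rho$. Since $R>2A$, $(\mathrm P_\tau)$ places the rescaled $F$ between $\hU\pm2\psi$ near $\p B_R$. So Lemma \ref{core}(4) gives the boundary conditions needed to slide from $s=1+2T/\rho$ to $s=0$. By Lemma \ref{core}(5) and \eqref{first},
\[
Y_\ep-\tfrac13\tau\psi\leq F\leq Y_\ep+\tfrac13\tau\psi\qquad\text{on }\{A\rho/4\leq r\leq2A\rho\}.
\]
Thus $F$ lies between $Y_\ep\pm\tau\psi$ on $O=\{r>A\rho/2\}$, and strictly between $Y_\ep\pm\frac12\tau\psi$ on $\p O$. By Lemma \ref{fine}, we can slide $Y_\ep\pm\tau'\psi$ on $O$ from $\tau'=\tau$ to $\tau'=\tau/2$. As $2^{-2/7}>1/2$, this proves $(\mathrm P_{\tau/2})$.

\textbf{Step 4. Global minimality.}
By induction, $(\mathrm P_\tau)$ holds for $\tau=2^{-j}\tau_0$ and all $j$. So $F=E$ up to a null set. Now let $F'\subset\Om$ be any set of finite perimeter with $|F'|=|E|$. By Lemma \ref{collar},
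\[
\mcE(F')\geq\mcE(F'\cap\{z<T\})\geq\mcE(E),
\]
with equality throughout only if $F'=E$ up to a null set. The volume terms cancel, which proves (1).

\textbf{Step 5. The singular set and the shape of $\Om$.}
The interface $M$ is the graph of $Y_\ep$ over $\overline{D_\ep}$. Where $x\neq0$, it is a smooth hypersurface whose boundary meets $\p\Om$ at the angle $\theta$. The remaining points form the round $(n-8)$-sphere
\[
\Sigma=\{X'=0,\ |X''|=e^{-\theta\ell g(0)}\}\subset\p\Om .
\]
Suppose that $X_0\in\Sigma$ were regular. Boundary points of $M$ accumulate at $X_0$, so $X_0$ would be a boundary point too, with contact angle $\theta$. The conormal of $M$ at $X_0$ is orthogonal to $\Sigma$. Its projection to $T_{X_0}\p\Om=\R^7\oplus T_{X_0}\Sigma$ is therefore a vector of length $\cos\theta\neq0$ in $\R^7$. But the map $(X',X'')\mapsto(-X',X'')$ preserves $M$ and fixes $X_0$, so it fixes this vector. This is impossible, and $\sing M=\Sigma$.

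All of the above holds whenever $\theta$ and $\ell$ are both small. Fix such an $\ell$. The radial function of $\Om$ is $\varrho(\omega)=\exp(-\theta\ell g_\ep(\omega'/\ell))$, so $\|\varrho-1\|_{C^j}\leq C_j\theta$ by Proposition \ref{exact}(1). In particular, $\Om$ is uniformly convex for small $\theta$.
\end{proof}

\section{Minimizers with prescribed topology}\label{Sec7}

\begin{proof}[Proof of Theorem \ref{topology}]
We repeat the construction without the cone, and without symmetry. Let $X'$ now consist of the first $n-1$ coordinates. A function of $x\in\R^{n-1}$ that is constant for large $r$ is lifted to the upper hemisphere and extended by that constant. Formulas \eqref{Hexp}, \eqref{Aexp} and Section \ref{Sec3} are unchanged.

Choose a smooth $\psi>0$, constant for large $r$, with $\De\psi<0$ on $\overline D$. As in \eqref{robin}, $D$ has a defining function $Y_0$ with $|\n Y_0|=1$ and $\p_N|p[Y_0]|^2>0$ on $\p D$. Outside $D$, compose $Y_0/\psi$ with a function of slope in $[0,1]$ which is the identity near $0$ and quickly becomes constant. Then $|p[Y_0]|<1$ on $\{Y_0<0\}$.

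Let $D'=\{Y_0>\eta\psi\}$ with $\eta$ small. Near $\p D'$ we have $|p[Y_0]|>1$, and $p[Y_0]$ points into $D'$. Define $b$, $W_0$ and $W$ as in Proposition \ref{design}. Put $Y=Y_0+b$ and $f=-\De Y-\Lambda_0\chi_2$, where $\chi_2$ vanishes near $\overline D$ and equals $1$ wherever $\De\psi\geq0$. Construct $g$ from $f$ as before. For large $\kappa$, then large $\tau_2$, and then large $\Lambda_0$, the proof of Proposition \ref{design} gives the following: $f>C_W$ on $\overline W$, $|Y|<\tau_2\psi$, and $Y\pm\tau\psi$ are limit barriers on all of $\R^{n-1}$ for $0<\tau\leq\tau_2$.

We have $\De(g+Y)=\Lambda_0$ on a smooth neighborhood of $\overline D$. Apply the implicit function theorem to the Dirichlet problem there, and cut off. This gives functions $u_\ep$ converging smoothly to $g+Y$, equal to $g+Y$ outside that neighborhood, with $H[u_\ep]=\Lambda$ on a smaller fixed neighborhood of $\overline D$. As in Step 2 of Proposition \ref{exact}, choose $a_\ep\to1$ so that $Y_\ep=a_\ep Y$ and $g_\ep=u_\ep-Y_\ep$ satisfy $\mcB_\ep[Y_\ep]=0$ on $\p D$.

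Now $\mcM_\ep[Y_\ep]=0$ on a full neighborhood of $\overline D$. So the proof of Lemma \ref{fine} shows that $Y_\ep\pm\tau\psi$ are barriers on $\R^{n-1}$ for $0<\tau\leq\tau_0$, with $\tau_0$ small and independent of $\ep$.

Let $F$ minimize $\mcE$ in the collar. Slide $Y+\tau_2\psi+s$ down to $s=0$, then $Y\pm\tau\psi$ from $\tau_2$ to $\tau_0/2$, and finally $Y_\ep\pm\tau\psi$ from $\tau_0$ towards $0$. This shows that $F$ is the set \eqref{E}, whose interface is a smooth graph over $\overline D$. Global minimality, uniqueness and the bounds on $\varrho$ follow as in Section \ref{Sec6}.
\end{proof}

\end{document}
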